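# Model-free linear regression in every dimension: sharp rates and the efficiency threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate a contrast of the best linear predictor, and its residual variance, from $n$ observations with $p$ covariates. We assume four moments, but no linear model, no sparsity and no knowledge of the covariance matrix. We show that the efficient linear representation is attainable if and only if $p=o(n)$. For well-conditioned designs we determine the minimax risk up to constants in every dimension. It is governed by a fourth-moment dimension $D$, which need not be close to $p$. Root-$n$ estimation is possible exactly when $D/n$ is bounded below one, and at $D=n$ the risk is of order $(\log n)/n$.

## 1. Problem and results

Let $(X_i,Y_i)$, $i\le n$, be i.i.d. copies of $(X,Y)\in\mathbb R^p\times\mathbb R$. Put
$$\Sigma=\mathbb EXX^\top,\qquad \Gamma=\mathbb EXY,\qquad \beta=\Sigma^{-1}\Gamma,\qquad \sigma^2=\mathbb EY^2-\Gamma^\top\Sigma^{-1}\Gamma .$$
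The targets are $\sigma^2$ and $\ell^\top\beta$ for a given unit vector $\ell$. How large can $p$ be before classical rates fail, and what is the best rate after that?

### Previous results

- **Without a linear model.** The deterministic inequalities of Kuchibhotla, Brown, Buja, George and Zhao [1] give least squares a linear representation with remainder of order $p/n$ under light tails. This is negligible when $p=o(\sqrt n)$. Chang, Kuchibhotla and Rinaldo [2] reached $p=o(n^{2/3})$ by bias correction. The best result we know is that of Chang and Kuchibhotla [3], who reach $p\log^2n=o(n)$ under fourth moments.

- **Residual variance with unknown $\Sigma$.** Verzelen and Gassiat [4] showed that consistency is impossible when $p\ge n^{1+c}$. For a true linear model with an independent-component design, the bound of Kong and Valiant [5] gives error $\exp(-c\log n/\log\log n)$ when $p\asymp n$. Their lower bounds concern a fixed accuracy. They leave open the misspecified case with unknown $\Sigma$.

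- **A contrast with $p>n$.** Chen, Liu and Mukherjee [6] obtained consistency. Lu [7] found the minimax mean squared error $n^{-\omega(p/n)}$, with $\omega$ as below, when $1<\liminf p/n\le\limsup p/n<\infty$. He assumes a true linear model, independent noise, a design generated by i.i.d. entries, and moments of all orders.

### Setting

Let $\xi\in\mathbb R^d$, $d\in\{p,p+1\}$, be the whitened version of $(X,Y)$. That is, its coordinates form an $L^2$-orthonormal basis for the span of the coordinates of $(X,Y)$. Fix $L$ with $L^4\ge3$ and $\kappa>1$. We use three conditions:
$$\mathbb E(u^\top\xi)^4\le L^4|u|^4\quad\text{for all }u,\tag{1}$$
$$\mathbb E\,|\xi|^2\xi\xi^\top\preceq DI,\tag{2}$$
$$\kappa^{-1}I\preceq\Sigma\preceq I,\qquad \mathbb EY^2\le1.\tag{3}$$
Let $\mathcal P_D$ be the class of laws satisfying (1)–(3). Let $\mathcal G\subset\mathcal P_{p+3}$ be the centred Gaussian laws satisfying (3). By Cauchy–Schwarz, (1) implies (2) with $D=L^4(p+1)$, and also with $D=p+1+L^2\operatorname{sd}(|\xi|^2)$.

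Put $b=1-1/\kappa$. Set $\omega(\gamma)=1$ for $\gamma\le1$. For $\gamma>1$, let $\omega(\gamma)\in(0,1)$ be the harmonic measure of the outer circle of $\{|z|<\sqrt\gamma\}\setminus[0,b]$, seen from $z=1$. This is Lu's exponent; for example, $\omega(2)\approx0.78$ when $\kappa=2$. For real $q>0$ define
$$\varepsilon(n,q)^2=\Big(|q-n|+\frac n{\log n}\Big)^{-\omega(q/n)} .$$

Throughout, $c$, $C$ and the constants in $\lesssim,\asymp$ depend only on $\kappa$ and $L$.

**Theorem 1.** Let $\theta$ be $\ell^\top\beta$ or $\sigma^2$. For all $n\ge2$, $p\ge1$ and $p+3\le D\le L^4(p+3)/3$,
$$\inf_{\hat\theta}\sup_{\mathcal P_D}\mathbb E(\hat\theta-\theta)^2\asymp\varepsilon(n,D)^2,
\qquad
\inf_{\hat\theta}\sup_{\mathcal G}\mathbb E(\hat\theta-\theta)^2\asymp\varepsilon(n,p)^2 .$$
The upper bound holds for every $D$. The estimator uses $\kappa$ and $D$.

| Regime | Minimax mean squared error |
|---|---|
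| $D\le n-n/\log n$ | $1/(n-D)$ |
| $\lvert D-n\rvert\le n/\log n$ | $(\log n)/n$ |
| $D\ge n+n/\log n$ | $(D-n)^{-\omega(D/n)}$ |

The second theorem needs no bounds on the spectrum of $\Sigma$. Assume that $\Sigma$ is invertible and $\sigma>0$, and put $\Lambda^2=\sigma^2\,\ell^\top\Sigma^{-1}\ell$. The remainder in the efficient linear representation of an estimator $\hat\theta$ is
$$\operatorname{Rem}(\hat\theta)=\hat\theta-\ell^\top\beta-\frac1n\sum_{i=1}^n\ell^\top\Sigma^{-1}X_i(Y_i-X_i^\top\beta).$$

**Theorem 2.** Here the constants depend only on $L$.

(a) If $p\le cn$, there is an estimator such that, for every law satisfying (1),
$$\mathbb E[\operatorname{Rem}(\hat\theta)^2\,1_{\mathcal E}]\le C\Lambda^2p/n^2$$
for some event $\mathcal E$ of probability at least $1-Ce^{-cn}$.

(b) For large $n$, any $p\ge2$ and any estimator, some Gaussian law has $|\operatorname{Rem}(\hat\theta)|\ge c\Lambda\sqrt{\min(p,n)}/n$ with probability at least $c$.

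Thus $\sqrt n\operatorname{Rem}(\hat\theta)/\Lambda\to0$ in probability can hold uniformly if and only if $p=o(n)$.

### What is new

1. Theorem 2 replaces the condition $p\log^2n=o(n)$ of [3] by a necessary and sufficient one, and gives the optimal remainder.
2. Theorem 1 gives the model-free minimax rate and shows that the threshold is $D=n$, not $p=n$. For large $L$, root-$n$ estimation can be impossible even when $p/n$ is small.
3. Theorem 1 gives the sharp rate for $\sigma^2$, the problem of [4,5].
4. It covers $p/n\to1$ and $p/n\to\infty$. To our knowledge the critical rate $(\log n)/n$ is new even for Gaussian data.

The statement for $\ell^\top\beta$ over $\mathcal G$, with $p/n$ in a compact subset of $(1,\infty)$, is Lu's.

### Method

The idea of [1] is to treat $(\Sigma,\Gamma)\mapsto\Sigma^{-1}\Gamma$ as a deterministic map, bound its variation in a suitable norm, and only then insert estimates. That paper uses the operator norm, in which $\Sigma$ cannot be estimated once $p\asymp n$. Our bound (4) is also deterministic, but we use a weighted $\ell^2$ norm on the moments $u^\top(I-\Sigma)^kv$.

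The main probabilistic step bounds the variance of U-statistics of order $\log n$ from four moments, without losing a constant factor per order. The lower bound uses a prior whose posterior is exactly Gaussian.

## 2. The deterministic part

Let $f(x)=1/(1-x)$ and $K=\lceil4\log n/\log(1/b)\rceil$, so that $b^K\le n^{-4}$. For $g=\sum g_kx^k$ write
$$\|g\|_\infty=\max_{[0,b]}|g|,\qquad \|g\|_\tau^2=\sum_kg_k^2\tau^{2k}.$$
Let $\Sigma$ satisfy (3), let $|u|,|v|\le1$, and put $m_k=u^\top(I-\Sigma)^kv$. By the spectral theorem, any numbers $\hat m_k$ and any polynomial $g$ satisfy
$$\Big|\sum_kg_k\hat m_k-u^\top\Sigma^{-1}v\Big|\le\|g-f\|_\infty+\Big|\sum_kg_k(\hat m_k-m_k)\Big|.\tag{4}$$

The next lemma solves the resulting extremal problem. The function $\Phi^k+\Phi^{-k}$ and the use of the two-constants theorem appear in [7]. Using the Hardy norm $\|\cdot\|_\tau$ in place of a supremum norm makes the solution uniform in $\gamma$.

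**Lemma 3.** Let $n$ be large, $\gamma=q/n\ge\frac12$, $\rho=\sqrt\gamma$, $\tau=\max\{\rho,\,b+(1-b)\rho\}$ and $\varepsilon=\varepsilon(n,q)$.

(a) Some real polynomial $g$ of degree at most $K$ satisfies $\|g-f\|_\infty^2+\frac\gamma n\|g\|_\tau^2\lesssim\varepsilon^2$.

(b) Every real polynomial $h$ satisfies $\|h-f\|_\infty^2+\frac1{\gamma n}\|h\|_\rho^2\gtrsim\varepsilon^2$.

*Proof.* Write $N=|q-n|+n/\log n$ and $\omega=\omega(\gamma)$.

For $\gamma>1$, let $\Phi$ map the slit disc conformally onto $\{1<|w|<R\}$, with the slit corresponding to the unit circle and $\Phi(1)>0$. Then $\Phi(1)=R^\omega$ and $\Phi(\bar z)=\overline{\Phi(z)}$. We first show that
$$\gamma^\omega\le R^{2\omega}\le C,\qquad 1-\omega\le C(\gamma-1).\tag{5}$$
Let $\Psi$ be the exterior map of $[0,b]$, given by $\Psi+1/\Psi=4z/b-2$. On $|z|=\rho$ we have $\rho/b\le|\Psi|\le7\rho/b$. Monotonicity of the conformal modulus gives $\rho/b\le R\le7\rho/b$. Comparison with $\log(|z|/b)$ and with $\log|\Psi|$ gives
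$$\frac{\log(1/b)}{\log(\rho/b)}\le\omega\le\frac{\log\Psi(1)}{\log(\rho/b)} .$$
These bounds prove (5). In particular $1/n\lesssim\varepsilon(n,q)^2\le1$ for all $n\ge2$ and $q>0$.

**(a)** If $\gamma\le1+1/\log n$, take $g=1+x+\dots+x^K$. Then $\|g-f\|_\infty\lesssim n^{-4}$ and
$$\|g\|_\tau^2\lesssim\min\{K,\,1/(1-\gamma)_+\}\lesssim n/N\le n\varepsilon^2 .$$

Otherwise $\tau=\rho$. Put $N'=n(\gamma-1)/\gamma\in[1,n]$ and $k=\lfloor\log N'/(2\log R)\rfloor$. By Schwarz reflection, $T=\Phi^k+\Phi^{-k}$ is holomorphic in the whole disc. It satisfies $|T|\le2$ on $[0,b]$, $|T|\le2R^k$ on the disc, and $T(1)\ge R^{k\omega}$.

The function $g=f\cdot(1-T/T(1))$ is holomorphic in the disc, with real coefficients. The mean of $|f|^2$ on $|z|=\rho$ is $1/(\gamma-1)$. Hence, using (5),
$$\|g-f\|_\infty^2\lesssim R^{-2k\omega}\lesssim N'^{-\omega},\qquad
\frac\gamma n\|g\|_\rho^2\le\frac{9R^{2k(1-\omega)}}{N'}\le9N'^{-\omega}.$$
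Since $N\le2\gamma N'$, (5) gives $N'^{-\omega}\lesssim\varepsilon^2$. Finally $|g_j|\le3\sqrt n$, so truncation at degree $K$ changes $g$ on $[0,b]$ by $O(n^{-3})$.

**(b)** Let $\delta^2$ be the left side, and put $\gamma_1=(1+b)/2$. If $\gamma\le\gamma_1$, then $\delta^2\ge(h_0-1)^2+h_0^2/n\gtrsim1/n$, which suffices.

Let $\gamma>\gamma_1$ and $Q=1-(1-z)h$, so that $|Q|\le\delta$ on $[0,b]$. For $\gamma\ne1$, put $a=\min(\gamma,1)$ and let $w$ be the harmonic measure of the circle $|z|=\rho$ in the slit disc, seen from $a$.

On the circle, harmonic measure is dominated by the Poisson kernel of the full disc at $a$. With respect to normalized arc length, this kernel equals $|\gamma-1|/|1-z|^2$. Subharmonicity of $\log|Q|$, Jensen's inequality and $w^{-w}\le2$ give
$$|Q(a)|^2\le2\,\delta^{2(1-w)}\big(2+2|\gamma-1|\,\|h\|_\rho^2\big)^w.\tag{6}$$

*Case $\gamma\le\gamma_*:=1-C_1/\log n$, with $C_1$ large.* If $(1-\gamma)\|h\|_\rho^2\ge\frac14$, we are done. Otherwise Cauchy–Schwarz gives $(1-\gamma)|h(\gamma)|\le\frac12$, so (6) yields $\delta^{2(1-w)}\ge1/20$.

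Fix $b'\in(b,\gamma_1)$. On $|z|=b'$, the harmonic measure of the slit is at least a constant, by monotonicity in $\rho$. Comparison with $\log(\rho/|z|)$ then gives $1-w\ge c(1-\gamma)$. For large $C_1$ it follows that $\delta^2\ge n^{-1/2}\gtrsim\varepsilon^2$.

*Case $\gamma>\gamma_*$.* Since $\|h\|_\rho$ increases with $\rho$, the previous case at $\gamma_*$ gives $\gamma\delta^2\gtrsim(\log n)/n$. By (5), this suffices when $\gamma\le1+1/\log n$.

For larger $\gamma$ it gives $\gamma N\delta^2\gtrsim1$. Then (6), with $Q(1)=1$, gives $1\lesssim\delta^2(\gamma N)^\omega\lesssim\delta^2N^\omega$. ∎

By (4) and part (a), for fixed $\gamma>1$ the regression map is Hölder continuous with exponent $\omega(\gamma)$ in the norm $(\sum\gamma^{-k}m_k^2)^{1/2}$. This resembles the Lipschitz bound of [1].

We also need the following stability property:
$$n'\asymp n,\quad\Big|\frac{q'}{n'}-\frac qn\Big|\lesssim\frac{1+q/n}{\log n}\quad\Longrightarrow\quad\varepsilon(n',q')\asymp\varepsilon(n,q).\tag{7}$$
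If $n$ is bounded or one of the two ratios is below $\frac12$, both rates are of order $n^{-1/2}$. Otherwise insert the polynomial from (a) for one pair into (b) for the other, and use $(1+C/\log n)^K\lesssim1$.

In particular, Theorem 1 gives the Gaussian rate $\varepsilon(n,p)^2$ as an upper bound whenever $\operatorname{sd}(|\xi|^2)\lesssim(n+p)/\log n$.

## 3. The upper bound in Theorem 1

Let $\mathbb U[h]$ be the average of a kernel $h$ over all ordered tuples of distinct observations. For the target $\ell^\top\beta$, put
$$\hat m_k=\mathbb U\big[\ell^\top(I-X_1X_1^\top)\cdots(I-X_kX_k^\top)X_{k+1}Y_{k+1}\big].$$
For the target $\Gamma^\top\Sigma^{-1}\Gamma$, replace $\ell$ by $X_{k+2}Y_{k+2}$. These statistics are unbiased for $m_k$ with $(u,v)=(\ell,\Gamma)$ and $(\Gamma,\Gamma)$ respectively. Such statistics go back to [8] and [5].

**Proposition 4.** Let $n$ be large, $\gamma=D/n\ge\frac12$, and $\rho,\tau$ as in Lemma 3. For every law in $\mathcal P_D$ and every real polynomial $g$ of degree at most $K$,
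$$\operatorname{Var}\Big(\sum_kg_k\hat m_k\Big)\lesssim\frac\gamma n\|g\|_\tau^2 .$$

The upper bound follows from (4), Lemma 3(a) and Proposition 4. If $D<n/2$, first increase $D$ to $n/2$. For $\sigma^2$, also estimate $\mathbb EY^2$ by its sample mean, which has variance at most $L^4/n$. For bounded $n$, use the estimator $0$. The bound for $\mathcal G$ follows from (7).

### 3.1 Symmetrized products

Condition (1) and Minkowski's inequality give $(\mathbb E|H\xi|^4)^{1/4}\le L\|H\|_F$ for every linear map $H$. Taking traces in (2) gives $d^2\le\mathbb E|\xi|^4\le dD$. Hence $d\le D$ and $\mathbb E|\xi|^4\le D^2$.

Let $\psi$ be a symmetric function of $l\ge0$ independent copies of $\xi$, with values in $\mathbb R^d\otimes\mathcal K$ for a Euclidean space $\mathcal K$. Matrices act on the first factor, and $\|\psi\|$ is the $L^2$ norm. Fix a unit vector $u$. We use creation and annihilation operators, as on Fock space:
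$$(\mathsf a\psi)(\xi_1,\dots,\xi_{l+1})=\frac1{\sqrt{l+1}}\sum_{i=1}^{l+1}\xi_i\xi_i^\top\psi(\xi_{-i}),
\qquad
\partial\psi=\sqrt l\;\mathbb E_\xi\big[(u^\top\xi)\,\psi(\xi,\cdot)\otimes\xi\big].$$
The extra tensor factor in $\partial\psi$ is absorbed into $\mathcal K$, and $\partial\psi=0$ if $l=0$. The operator $\partial$ commutes with deterministic linear maps. Separating the term $i=1$ in $\mathsf a\psi$ gives
$$\partial\mathsf a=\mathsf a\partial+\mathcal T,\qquad \mathcal Tv=\mathbb E[(u^\top\xi)(v^\top\xi)\,\xi\otimes\xi].\tag{8}$$

**Lemma 5.**

1. $\|\mathsf a\psi\|^2\le(D+lL^3\sqrt D)\|\psi\|^2$.
2. $\|H\mathsf a\psi\|^2\le(l+1)L^4\|H\|_F^2\|\psi\|^2$ for every linear map $H$ with domain $\mathbb R^d$.
3. If $\psi$ is $\mathbb R^d$-valued, then $\|u^\top\mathsf a\psi\|^2\le L^4\|\psi\|^2+\|\partial\psi\|^2$.
4. $|\mathcal Tv|\le L^4\sqrt D\,|v|$ and $\|\mathcal T\|_F^2\le L^5D^{3/2}$.

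*Proof.* Let $\xi'$ be an independent copy of $\xi$. Write $\psi=\psi(\xi,\cdot)$ and $\psi'=\psi(\xi',\cdot)$, with the other arguments shared.

*Part 1.* The diagonal terms of $\|\mathsf a\psi\|^2$ total at most $D\|\psi\|^2$, by (2). The cross terms total $l\,\mathbb E[(\xi^\top\xi')\langle\xi^\top\psi',\xi'^\top\psi\rangle]$. Terms with $\xi=0$ or $\xi'=0$ vanish. By the weighted AM–GM inequality and symmetry, the expectation is at most
$$\mathbb E\Big[\frac{|\xi^\top\xi'|}{|\xi'|}\,|\xi|\,|\xi^\top\psi'|^2\Big]\le L\cdot\sqrt D\cdot L^2\|\psi\|^2 .$$
The last step is Hölder's inequality in $\xi$ with exponents $4,4,2$.

*Part 2.* Use the triangle inequality and then Cauchy–Schwarz.

*Part 3.* The diagonal terms total at most $L^4\|\psi\|^2$. Viewing $\partial\psi$ as a $d\times d$ matrix, the cross terms total $\mathbb E\operatorname{tr}[(\partial\psi)^2]\le\|\partial\psi\|^2$.

*Part 4.* As a matrix, $\mathcal Tv$ has operator norm at most $L^4|v|$. Also
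$$\|\mathcal T\|_F^2=\mathbb E[(u^\top\xi)(u^\top\xi')(\xi^\top\xi')^3]\le L^2(L\sqrt D)^3$$
by Hölder's inequality. ∎

Let $A=\xi\xi^\top-I$. Inside $\mathbb U$, each occurrence of $A$ uses its own observation. Write $(n)_j=n!/(n-j)!$. For deterministic linear maps $H_i$ and a vector $v$ making the product scalar,
$$\mathbb E\,\mathbb U[H_1AH_2A\cdots H_jAv]^2\le\frac{\|H_1\mathsf aH_2\mathsf a\cdots H_j\mathsf av\|^2}{(n)_j}.\tag{9}$$
Indeed, the kernel is completely degenerate, so the left side equals $j!/(n)_j$ times the squared norm of its symmetrization. Centring each factor is an orthogonal projection that commutes with symmetrization. So this norm can only increase when $A$ is replaced by $\xi\xi^\top$. The expression with $\mathsf a$ is $\sqrt{j!}$ times the symmetrized uncentred kernel.

### 3.2 Proof of Proposition 4

Write $X=J\xi$ and $Y=\eta^\top\xi$, so that $JJ^\top=\Sigma$, $|\eta|\le1$ and $\Gamma=J\eta$. With $M=I-\Sigma$,
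$$I-XX^\top=M-JAJ^\top,\qquad XY=\Gamma+JA\eta.\tag{10}$$

Let $\mathcal H$ be the space of polynomials of degree at most $K$, with norm $\|\cdot\|_\tau$. Define $(Sg)_k=g_{k+1}$ and $\mathsf eg=g_0$. Then $\tau^2\|Sg\|_\tau^2+(\mathsf eg)^2=\|g\|_\tau^2$. On $\mathbb R^d\otimes\mathcal H$ put
$$F=\sum_{k\ge0}J^\top M^kJ\otimes S^k .$$
Diagonalizing $J^\top J$ and using $\|S\|\le1/\tau$ gives
$$\|F\|\le\max_{x\in[0,b]}\frac{1-x}{1-x/\tau}\le\frac\tau\rho ,$$
because $\tau\ge x+(1-x)\rho$ on $[0,b]$. Note also that $b/\tau\le1-c$ and $\gamma/\tau^2\ge\frac12$.

**Step 1: reduction.** Expand $\sum g_k\hat m_k$ using (10). The terms with no $A$ give the mean. The terms with one $A$ have total $L^2$ norm at most
$$L^2n^{-1/2}\sum_k|g_k|(k+2)b^{k-1}\lesssim n^{-1/2}\|g\|_\tau.$$

Group the other terms by the deterministic factors before the first $A$ and after the last $A$. Their sum is $\sum_{s,t\ge0}V(u_s,v_t,S^{s+t}g)$, where $|u_s|\le b^{s-1}$, $|v_t|\le b^{t-1}$ and
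$$V(u,v,g)=\sum_{j=0}^K(-1)^j\,\mathbb U\big[u^\top A\,\mathsf eF(ASF)^jA(v\otimes g)\big].$$
Explicitly, $v_0=\eta$ and $v_t=-J^\top M^{t-1}\Gamma$ for $t\ge1$. For the quadratic target $u_s=v_s$. For the contrast, $u_0=0$ and $u_s=-J^\top M^{s-1}\ell$.

Since $b/\tau\le1-c$, it suffices to prove $\mathbb EV(u,v,g)^2\lesssim D\|g\|_\tau^2/n^2$ for unit vectors $u,v$.

Put $\tilde D=D+(K+1)L^3\sqrt D$, $\tilde n=\tilde D/\gamma$ and $P_j=\mathsf eF(\mathsf aSF)^j$. Since $D\ge n/2$, we have $(n)_{j+2}\gtrsim n^2\tilde n^j$ for $j\le K$. Degenerate U-statistics of different orders are orthogonal. So (9) and Lemma 5(3) give
$$\mathbb EV^2\lesssim n^{-2}\sum_{j=0}^K\tilde n^{-j}\Big(\|P_j\mathsf a(v\otimes g)\|^2+\|\partial P_j\mathsf a(v\otimes g)\|^2\Big).\tag{11}$$

**Step 2: telescoping.** Let $\psi$ have at most one argument, and put $\psi_j=(\mathsf aSF)^j\psi$. By Lemma 5(1), for $j\le K$,
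$$\|\psi_{j+1}\|^2\le\frac{\tilde D}{\tau^2}\big(\|F\psi_j\|^2-\|P_j\psi\|^2\big)\le\tilde n\Big(\|\psi_j\|^2-\tfrac12\|P_j\psi\|^2\Big).$$
Dividing by $\tilde n^{j+1}$ and summing gives
$$\sum_{j=0}^K\tilde n^{-j}\|P_j\psi\|^2\le2\|\psi\|^2.\tag{12}$$
So the first terms in the sum in (11) total at most $2D\|g\|_\tau^2$.

**Step 3: the commutators.** By (8),
$$\partial P_j\mathsf a(v\otimes g)=P_j\mathcal T(v\otimes g)+\sum_{i=0}^{j-1}\mathsf eF(\mathsf aSF)^i(\mathcal TSF\mathsf a)(SF\mathsf a)^{j-1-i}(v\otimes g).$$
By (12) and Lemma 5(4), the first term contributes $O(D\|g\|_\tau^2)$ to the sum in (11).

In the other terms, $\mathsf aSF$ and $SF\mathsf a$ have norm at most $\sqrt{\tilde n}$. Expanding $F$ and applying parts 2 and 4 of Lemma 5 gives
$$\|\mathcal TSF\mathsf a\|\lesssim\sum_k\tau^{-k-1}b^k\sqrt K\,\|\mathcal T\|_F\lesssim\rho^{-1}\sqrt K\,D^{3/4}\le\sqrt{\tilde nK}\,D^{1/4}.$$
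These terms therefore contribute $O(K^4\sqrt D\,\|g\|_\tau^2)=O(D\|g\|_\tau^2)$. ∎

## 4. Proof of Theorem 2

**(a)** First suppose that (3) holds with $\kappa=3$. Take $g=1+x+\dots+x^K$, $D=L^4(p+1)$ and $\tilde D$ as above. Expand $\sum g_k\hat m_k$ by (10).

The terms with no $A$ sum to $\ell^\top\beta+O(n^{-4})$. Up to an $L^2$ error $O(Kn^{-4})$, the terms with one $A$ sum to
$$\mathbb U[\ell^\top\Sigma^{-1}JA(\eta-J^\top\beta)]=\frac1n\sum_i\ell^\top\Sigma^{-1}X_i(Y_i-X_i^\top\beta).$$

Each term with $j\ge2$ factors $A$ has the form in (9). The products of the norms of the deterministic factors, summed over all such terms, total at most $2\cdot3^{j+1}$. Apply Lemma 5(2) to the leftmost $\mathsf a$ and Lemma 5(1) to the others; the rightmost has $l=0$. The terms with $j\ge2$ then have total $L^2$ norm at most
$$\sum_{j=2}^{K+1}2\cdot3^{j+1}\Big(\frac{jL^4D\tilde D^{j-2}}{(n)_j}\Big)^{1/2}\lesssim\frac{\sqrt p}n ,$$
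because $p\le cn$ ensures $\tilde D\le n/100$.

To remove (3), we build a median-of-means pilot on half of the sample. Let $Z=(X,Y)$ and $G=\mathbb EZZ^\top$. Split the half-sample into blocks of size $\lceil250L^4\rceil$. For fixed $v$, Chebyshev's inequality shows that a block mean of $(v^\top Z)^2$ lies in $[\frac45,\frac65]\,v^\top Gv$ with probability at least $0.9$.

The events that a block mean lies above or below a threshold are defined by quadratic inequalities in $p+2$ parameters. By Warren's bound [9] they form a class of VC dimension $O(p)$. By the VC inequality, with probability at least $1-Ce^{-cn}$ the median block mean lies in $[\frac45,\frac65]\,v^\top Gv$ for all $v$.

Let $\hat G$ be the first positive definite rational matrix, in a fixed enumeration, for which this median lies in $[\frac34,\frac54]\,v^\top\hat Gv$ for all $v$. Take $\hat G=I$ if there is none. On the event above, $\frac35G\preceq\hat G\preceq\frac53G$. Put
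$$\hat\beta_0=\hat G_{XX}^{-1}\hat G_{XY},\quad H=(\tfrac53\hat G_{XX})^{-1/2},\quad X'=HX,\quad Y'=Y-X^\top\hat\beta_0,\quad \ell'=H\ell .$$

Given the pilot, $\mathbb EX'X'^\top$ has spectrum in $[\frac13,1]$, $\mathbb EY'^2\le3\sigma^2$, and $|\ell'|^2\le\ell^\top\Sigma^{-1}\ell$. The new target is $\ell^\top(\beta-\hat\beta_0)$. Condition (1) and the influence function are unchanged.

Apply the first part on the other half-sample; the estimator is linear in $\ell'$ and $Y'$, so their scales need not be known. Add $\ell^\top\hat\beta_0$. Then exchange the halves and average with weights proportional to their sizes.

**(b)** By rotation take $\ell=e_1$. Let $q=\min(p,n)-1$, $X\sim N(0,I)$ and $Y\mid X\sim N(X^\top\beta,1)$, so that $\Lambda=1$. Let $\beta$ vanish outside coordinates $2,\dots,q+1$, where it equals $\beta'\sim N(0,I_q/q)$.

Let $x$ be the first column of the design matrix and $G$ its next $q$ columns. Then $\operatorname{Rem}(\hat\theta)$ is a function of the data plus $x^\top G\beta'/n$. Given the data, it is Gaussian with variance
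$$n^{-2}x^\top G(qI+G^\top G)^{-1}G^\top x .$$
With probability at least $c$, we have $\|G\|^2\le9n$ and $|G^\top x|^2\ge nq/4$. The variance is then at least $q/(40n^2)$. Gaussian anti-concentration and averaging over $\beta'$ finish the proof. ∎

## 5. The lower bound in Theorem 1

Take $\ell=e_1$. We prove that every estimator satisfies
$$\sup_{\mathcal G}\mathbb P\big(|\hat\theta-\theta|\ge c\,\varepsilon(n,p)\big)\ge\tfrac14 .\tag{13}$$

This also gives the bound for $\mathcal P_D$. Put $\pi=(p+3)/D\in[3/L^4,1]$. Multiply a vector with law in $\mathcal G$ by an independent $\operatorname{Bernoulli}(\pi)/\sqrt\pi$. The new law is in $\mathcal P_D$ and has the same targets. Except with probability at most $1/16$, a sample of size $n$ from it can be simulated from $n'=\lceil\pi n+2\sqrt n\rceil$ Gaussian observations. By (7), $\varepsilon(n',p)\asymp\varepsilon(n,D)$.

From now on $\gamma=p/n$, $\rho=\sqrt\gamma$, $m=\min(n,p)$ and $\varepsilon=\varepsilon(n,p)$. All $o(1)$ terms are uniform in $p$.

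### 5.1 A spectral lemma

Put $t(\lambda)=(n+p-\lambda)/(2\sqrt{np})$. In the variable $t=\cos\phi$, the Marchenko–Pastur law of the nonzero eigenvalues is
$$\varrho(d\phi)=\frac pm\cdot\frac{2\sin^2\phi}{\pi|e^{i\phi}-\rho|^2}\,d\phi,\qquad 0<\phi<\pi .$$

**Lemma 6.** For each $\epsilon_0>0$ there is $\gamma_0<1$ with the following property. Let $\gamma\ge\gamma_0$, and let $W\in\mathbb R^{n\times p}$ have i.i.d. rows $N(0,\Omega^{-1})$, where $\Omega\succeq I$ and $r=\operatorname{rank}(\Omega-I)\le K+3$. With probability $1-o(1)$, uniformly in $\Omega$, the values of $t$ at the $m$ nonzero eigenvalues of $W^\top W$ lie in $[-1-\epsilon_0,1+\epsilon_0]$, and their empirical law is within $O(n^{-1/4})$ of $\varrho$ in Wasserstein-1 distance.

*Proof.* Let $\bar m=\max(n,p)$. We use two facts about the singular values of an $m\times\bar m$ standard Gaussian matrix.

- They lie within $\sqrt m+x$ of $\sqrt{\bar m}$ with probability at least $1-2e^{-x^2/2}$ [10].
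- They are distributed as those of a bidiagonal matrix with independent entries, with diagonal $\chi_{\bar m},\dots,\chi_{\bar m-m+1}$ and subdiagonal $\chi_{m-1},\dots,\chi_1$ [11].

On the range $\sqrt\lambda=\sqrt{\bar m}+O(\sqrt m)$, the function $t$ is bounded and is $O(m^{-1/2})$-Lipschitz in $\sqrt\lambda$.

Write $W=G\Omega^{-1/2}$ with $G$ standard Gaussian. Since $WW^\top\preceq GG^\top$, the first fact gives $t\ge-1-o(1)$. Choose $\gamma_0\ge\frac12$ so that $t(0)\le1+\epsilon_0$ for $\gamma\in[\gamma_0,1/\gamma_0]$. For larger $\gamma$, we have $WW^\top\succeq G_0G_0^\top$ with $G_0$ standard Gaussian of size $n\times(p-r)$, which gives $t\le1+o(1)$.

As $W-G$ has rank at most $r$, the two empirical distribution functions differ by at most $r/m$. It remains to treat $G$.

Cut the bidiagonal matrix into blocks of length of order $\sqrt m$. Replace the block starting after row $j$ by $\sqrt{\bar m-j}\,I+\sqrt{m-j}\,\Pi$, where $\Pi$ is a cyclic shift. With probability $1-o(1)$, every $\chi_k$ is within $m^{1/4}$ of $\sqrt k$. The change is then the sum of a matrix of norm $O(m^{1/4})$ and a matrix of rank $O(\sqrt m)$.

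Diagonalizing the circulants shows that the empirical law of $t$ is within $O(m^{-1/4})$ of the law of
$$t\Big(\big|\sqrt{\bar m-mu}+\sqrt{m-mu}\,e^{i\phi}\big|^2\Big),$$
where $u$ is uniform on $[0,1]$ and $\phi$ is an independent uniform angle. This law depends only on $\gamma$. The Marchenko–Pastur theorem along $(kn,kp)$, $k\to\infty$, identifies it as $\varrho$. ∎

### 5.2 Proof of (13)

Take $X\sim N(0,I)$ and $Y\mid X\sim N(sX(1),\frac12+s)$, where $X(1)$ is the first coordinate and $s\in\{0,\,0.1/\sqrt n\}$. Le Cam's two-point bound gives (13) with $n^{-1/2}$ in place of $\varepsilon$.

We may therefore assume $\varepsilon^2>C_0/n$, where the large constant $C_0$ is chosen last. Then $n>C_0$ and $\gamma>1-1/C_0$. In particular $\gamma\ge(1+b)/2$, and Lemma 6 applies with $\epsilon_0$ defined by $e^{\sqrt{2\epsilon_0}}=b^{-1/50}$.

**Step 1: two measures with close moments.** We use the duality between approximation and moment matching, as in [12]. Let $\zeta=b/(4(K+1)^2)$, $I_0=[\zeta,b-\zeta]$ and
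$$\delta=\inf_{\deg h\le K}\Big\{\max_{I_0}|f-h|+\Big(\frac1p\sum_{j=1}^Kh_j^2\gamma^j\Big)^{1/2}\Big\}.$$
Markov's polynomial inequality, applied to $1-(1-x)h$, gives $\|f-h\|_\infty\le2\kappa\max_{I_0}|f-h|$. In particular $|h_0|\le C$ for nearly optimal $h$. Lemma 3(b) now gives $\varepsilon^2\lesssim\delta^2+1/p$, so $\delta\gtrsim\varepsilon$.

By the Hahn–Banach theorem in $C(I_0)\oplus\mathbb R^K$, there is a signed measure $\mu$ on $I_0$ of total variation at most one whose moments $\mu_j$ satisfy
$$\int f\,d\mu=\delta,\qquad \mu_0=0,\qquad \sum_{j=1}^K\mu_j^2\gamma^{-j}\le\frac1p .$$
By Carathéodory's theorem, we may take $\mu$ supported on $r\le K+3$ points $x_1,\dots,x_r$. Put $w_j=\mu_j\rho^{-j}$. Since $|\mu_j|\le b^j$ and $\gamma\ge b$,
$$\sum_{j\ge1}w_j^2\le2/p.\tag{14}$$
For a small constant $\alpha$, choose probability measures $\nu_0,\nu_1$ on these points with $\nu_0-\nu_1=\alpha\mu$.

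**Step 2: the prior.** Put $s_i=x_i/(1-x_i)$ and $z_i=(p-nx_i)/s_i$, so that $s_iz_i\asymp p$. Draw $B=(B_1,\dots,B_r)\in\mathbb R^{p\times r}$ with density proportional to
$$\det(I+BB^\top)^{-n/2}\exp\Big(-\frac12\sum_iz_i|B_i|^2\Big).$$
Let $\Omega=I+BB^\top$, and let $W$ have $n$ i.i.d. rows $N(0,\Omega^{-1})$. The determinant in the prior cancels the one in the likelihood. Hence
$$\text{given }W,\text{ the }B_i\text{ are independent with laws }N\big(0,(z_iI+W^\top W)^{-1}\big).\tag{15}$$

For $a\in\{0,1\}$ put
$$y_a=\sum_i\sqrt{\nu_a(x_i)/s_i}\;B_i .$$
Let $O(y)$ be a measurable choice of orthogonal matrix with first column $y/|y|$. Under hypothesis $a$, form the data as follows. Take each row $v$ of $WO(y_a)$ and an independent $\xi_0\sim N(0,1)$, and set
$$Y=\frac{v_1+\xi_0}{\sqrt2},\qquad X=\Big(\frac{v_1-\xi_0}{\sqrt2},v_2,\dots,v_p\Big).$$
Given $B$, these observations are i.i.d. Gaussian. Their law lies in $\mathcal G$ if $\|B\|^2\le\kappa-1$. Reading off the joint precision matrix gives
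$$\sigma^2=\frac2{1+\Omega_a},\qquad \beta_1=\sigma^2-1,\qquad\text{where }\Omega_a=\frac{y_a^\top\Omega y_a}{|y_a|^2}.\tag{16}$$

**Step 3: the hypotheses are close.** The law of $W$ does not depend on $a$. By (15), given $W$ the vector $y_a$ is $N(0,p^{-1}C_a(W^\top W))$, where, with $t=t(\lambda)$,
$$C_a(\lambda)=\int\frac{p\,d\nu_a(x)}{p-nx+\lambda x/(1-x)}=\int\frac{(1-x)\,d\nu_a(x)}{1-2tx/\rho+x^2/\gamma}.$$
Let $\alpha\Delta$ be the difference of these functions for $a=0$ and $a=1$. We bound the sum of $\Delta^2$ over the eigenvalues of $W^\top W$.

If $p>n$, there are $p-n$ zero eigenvalues, and at each of them $\Delta=\sum_{j\ge1}w_j\rho^{-j}$. By (14) and Cauchy–Schwarz they contribute at most $(p-n)\cdot\frac2p\cdot\frac1{\gamma-1}\le2$.

For $|t|\le1+\epsilon_0$, the generating function of the Chebyshev polynomials $U_j$ of the second kind gives
$$\Delta=\sum_{j\ge1}w_j\big(U_j(t)-\rho\,U_{j-1}(t)\big).$$
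At $t=\cos\phi$ this reads $\Delta\sin\phi=\operatorname{Im}\big[(e^{i\phi}-\rho)\sum_jw_je^{ij\phi}\big]$. Therefore
$$m\int\Delta^2d\varrho\le\frac{2p}\pi\int_0^\pi\Big|\sum_jw_je^{ij\phi}\Big|^2d\phi=2p\sum_jw_j^2\le4 .$$

On $|t|\le1+\epsilon_0$ we have $|U_j|+|U_j'|\le2(j+1)^3b^{-j/50}$. Also $(1+\rho)|w_j|\lesssim n^{-1/2}$ for $j\le K$, and $(1+\rho)|w_j|\lesssim b^{j/2}$ for $j>K$. It follows that $|\Delta|+|d\Delta/dt|\lesssim n^{-2/5}$ on this interval.

Apply Lemma 6 conditionally on $B$. Replacing $\varrho$ by the empirical law costs $O(n\cdot n^{-4/5}\cdot n^{-1/4})=o(1)$. So, with probability $1-o(1)$, the sum of $\Delta^2$ over all $p$ eigenvalues is at most $7$.

On the same event, $C_a(\lambda)\ge p/(p+\kappa\lambda)\ge c$ at every eigenvalue. The Kullback–Leibler divergence between the two conditional Gaussian laws is then $O(\alpha^2)$. For small $\alpha$, Pinsker's inequality shows that $(W,y_0)$ and $(W,y_1)$ are within $0.1$ in total variation. The same holds for the data.

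**Step 4: the targets are separated.** Let $H_{ij}=B_i^\top B_j/\sqrt{s_is_j}-1_{\{i=j\}}$. By (15), the entries $H_{ij}$ with $i<j$ are centred and uncorrelated, with variance $O(1/p)$.

For the diagonal, put
$$v_i=B_i^\top(I+B_{-i}B_{-i}^\top)^{-1}B_i,\qquad G_i=z_i|B_i|^2+\frac{nv_i}{1+v_i}.$$
Given the other columns $B_{-i}$, the prior density of $B_i$ is proportional to $e^{-z_i|B_i|^2/2}(1+v_i)^{-n/2}$. Integration by parts gives $\mathbb E[(G_i-p)\varphi]=\mathbb E[B_i\cdot\nabla_i\varphi]$. Take $\varphi=1$ and $\varphi=G_i$, and note that $B_i\cdot\nabla_iG_i\le2G_i$. This gives $\mathbb EG_i=p$ and $\operatorname{Var}G_i\le2p$.

Next, $0\le|B_i|^2-v_i\le\sum_{j\ne i}(B_i^\top B_j)^2$, and the right side has mean $O(r/p)$. The function $s\mapsto z_is+ns/(1+s)$ equals $p$ at $s_i$ and has derivative at least $z_i$. Hence
$$\mathbb E|H_{ii}|\le\frac{\sqrt{2p}+Cr}{s_iz_i}\lesssim p^{-1/2}.$$
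Consequently $\mathbb E|u^\top Hv|\lesssim p^{-1/2}$ for fixed unit vectors $u,v$, and $\mathbb E\|H\|\lesssim r^2p^{-1/2}$.

With the unit vector $u=(\sqrt{\nu_a(x_i)})_i$,
$$\Omega_a=1+\frac{u^\top(I+H)\operatorname{diag}(s_i)(I+H)u}{1+u^\top Hu}.$$
Moreover $1+s_i=f(x_i)$ and $s_i\le\kappa-1-\zeta$, where $\zeta\asymp\log^{-2}n$. Thus, with probability at least $0.95$,
$$\Big|\Omega_a-\int f\,d\nu_a\Big|\le Cp^{-1/2},\qquad \|B\|^2\le(1+\|H\|)\max_is_i\le\kappa-1 .$$

The two integrals differ by $\alpha\delta\gtrsim\varepsilon>\sqrt{C_0/n}$. For large $C_0$ this dominates the fluctuations. By (16), on these events the laws lie in $\mathcal G$, and the values of each target under the two hypotheses lie in fixed intervals at distance at least $2c\varepsilon$.

By Step 3, every estimator therefore errs by at least $c\varepsilon$, for some law in $\mathcal G$, with probability at least $(1-0.1)/2-0.05>\frac14$. This proves (13) and completes the proof of Theorem 1. ∎

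## References

1. A. K. Kuchibhotla, L. D. Brown, A. Buja, E. I. George, L. H. Zhao. Uniform-in-submodel bounds for linear regression in a model free framework. arXiv:1802.05801.
2. W. Chang, A. K. Kuchibhotla, A. Rinaldo. Inference for projection parameters in linear regression: beyond $d=o(n^{1/2})$. arXiv:2307.00795.
3. W. Chang, A. K. Kuchibhotla. Sharp debiasing for smooth functional estimation in Banach spaces. arXiv:2604.01470.
4. N. Verzelen, E. Gassiat. Adaptive estimation of high-dimensional signal-to-noise ratios. arXiv:1602.08006.
5. W. Kong, G. Valiant. Estimating learnability in the sublinear data regime. arXiv:1805.01626.
6. X. Chen, L. Liu, R. Mukherjee. Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.
7. J. Lu. Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875.
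8. J. Robins, L. Li, E. Tchetgen Tchetgen, A. van der Vaart. Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* 2, 2008.
9. H. E. Warren. Lower bounds for approximation by nonlinear manifolds. *Trans. Amer. Math. Soc.* 133, 1968.
10. K. R. Davidson, S. J. Szarek. Local operator theory, random matrices and Banach spaces. *Handbook of the Geometry of Banach Spaces* I, 2001.
11. J. W. Silverstein. The smallest eigenvalue of a large dimensional Wishart matrix. *Ann. Probab.* 13, 1985.
12. O. Lepski, A. Nemirovski, V. Spokoiny. On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* 113, 1999.
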